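# Positivity for nonsymmetric Macdonald and SSV polynomials: the conjectures of Knop and Lapointe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two nonsymmetric forms of Macdonald's positivity conjecture due to Knop (2004) and Lapointe (2022), including Knop's refinement to marked diagrams. We also prove an analogue of Knop's conjecture for the Sahi–Stokman–Venkateswaran (SSV) polynomials of every metaplectic degree.

## 1. Introduction

### 1.1 Previous work

Saied [Sa] expands products of intertwiners to obtain a formula for the polynomials of [SSV], and deduces positivity in the limits $q\to0,\infty$. In metaplectic degree one these are the nonsymmetric Macdonald polynomials. For generic $q$, the basic problem is to extend to them Haiman's theorem that $K_{\lambda\mu}(q,t)\in\mathbb N[q,t]$ ([Ha]; see also [GH]). Three extensions have been proposed.

* Knop [Kn2] defined composition Kostka functions using Kazhdan–Lusztig bases. He proved that they lie in $\mathbb Z[q,t^{\pm1/2}]$ and conjectured positivity. Positivity was known for partitions and for $q=0$.
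* Lapointe [La] conjectured positivity for the $m$-symmetric Macdonald polynomials, which include both the symmetric and the nonsymmetric ones. Lapointe and Pena [LP] proved the case $t=1$.
* Blasiak, Haiman, Morse, Pun and Seelinger [BHMPS] conjectured Demazure atom positivity. Alexandersson [Al] disproved this.

We prove the first two conjectures in full.

### 1.2 Notation

We follow [La, §2]. On polynomials in $x_1,\dots,x_N$ put
$$T_i=t+\frac{tx_i-x_{i+1}}{x_i-x_{i+1}}(s_i-1),\qquad \tau_i=T_i^{-1},\qquad \Phi=T_{N-1}\cdots T_1x_1 .$$
For $a\in\mathbb N^N$ let $\phi a=(a_2,\dots,a_N,a_1+1)$ and
$$\operatorname{Inv}a=\#\{i<j:a_i<a_j\},\qquad \mathrm n(a)=\sum_{i<j}\min(a_i,a_j).$$
Let $r_a\in S_N$ rank the entries from largest to smallest, breaking ties from left to right. The monic nonsymmetric Macdonald polynomials are determined by $E_0=1$ and
$$\Phi\big(t^{\mathrm n(a)}E_a\big)=t^{\mathrm n(\phi a)}E_{\phi a},\tag{1}$$
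$$E_{s_ia}=\Big(\tau_i+(t^{-1}-1)\frac{\zeta}{1-\zeta}\Big)E_a,\qquad \zeta=q^{a_{i+1}-a_i}t^{r_a(i)-r_a(i+1)}\quad(a_i<a_{i+1}).\tag{2}$$
If $a_i=a_{i+1}$, then $T_iE_a=tE_a$. Setting $x_N=0$ kills $E_a$ if $a_N>0$, and deletes the last entry of $a$ otherwise.

Put $H_a=E_a|_{q=0}$. Then $H_a=x^a$ for decreasing $a$, and $H_{s_ia}=T_iH_a$ if $a_i>a_{i+1}$. By unitriangularity, the $H_a$ form a $\mathbb Z[t]$-basis of $\mathbb Z[t][x]$. Define
$$\langle H_a,H_b\rangle_N=\delta_{ab}\,t^{\operatorname{Inv}a}.$$
The $T_i$ are self-adjoint for this form.

For a composition $\eta\neq0$ let $l=l(\eta)$ be the position of its last nonzero entry, and put
$$\eta^*=(\eta_l-1,\eta_1,\dots,\eta_{l-1},0,\dots),\qquad u_\eta=q^{\eta_l}t^{\#\{j<l\,:\,\eta_j<\eta_l\}} .$$
The usual integral form is $\mathcal E_\eta=c_\eta E_\eta$, where $c_0=1$ and $c_\eta=(1-tu_\eta)c_{\eta^*}$.

### 1.3 Results

Let $v=t^{1/2}$ and $M^a=v^{-\operatorname{Inv}a}H_a$. With the operators $v\tau_i$ and $v^{1-N}\Phi$, the $M^a$ form the standard basis of the polynomial part of the spherical module of the affine Hecke algebra. Let $\underline M^a\in M^a+\sum_b v\mathbb Z[v]M^b$ be its Kazhdan–Lusztig basis. Knop's functions are the $v$-adic limits
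$$K_{\lambda\eta}=\lim_{N\to\infty}\big\langle\underline M^\lambda,\;v^{-\operatorname{Inv}\eta}\mathcal E_\eta\big\rangle_N ,$$
where compositions are padded with zeros. Knop identifies the module with polynomials differently. His Macdonald elements, normalized to be $M^\eta$ at $q=0$, obey the same recursions in the module and so equal ours.

Knop's recursion writes $\mathcal E_\eta$ as a sum of $2^{|\eta|}$ terms, indexed by sets of marked boxes (see §3).

**Theorem A (Knop's conjecture).** *For all compositions $\lambda,\eta$ we have $K_{\lambda\eta}\in\mathbb N[q,v]$. The same holds for the contribution of each marked term.*

Let $\mathcal R_m$ be the ring of series of bounded degree that are symmetric in $x_{m+1},x_{m+2},\dots$. It is the tensor product of the polynomials in $x_1,\dots,x_m$ with the symmetric functions of $X=x_1+x_2+\cdots$. For symmetric $s,s'$ and $a,b\in\mathbb N^m$ put
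$$(H_as,H_bs')=\langle H_a,H_b\rangle_m\,\langle s[X/(1-t)],s'\rangle_{\rm Hall}.$$
Write $X_j=X+x_1+\dots+x_j$.

Let $\Omega=(b;\mu)$, with $b\in\mathbb N^m$ and $\mu$ a partition. If $b$ is decreasing, let $\nu$ be the decreasing rearrangement of $(b,\mu)$, and set
$$o_j=j+\#\{i:\mu_i>b_j\},\qquad k_i=\#\{j:o_j\le i\},\qquad s^*_\Omega=\det\big(h_{\nu_i-i+j}[X_{k_i}]\big).\tag{3}$$
In general $s^*_\Omega=T_\sigma s^*_{(b^+;\mu)}$, where $\sigma$ is the shortest permutation taking the decreasing rearrangement $b^+$ to $b$.

For $\Lambda=(a;\lambda)$, the polynomial $P_\Lambda$ is the monic Hecke symmetrization of $E_{(a,\lambda,0,\dots)}$ in the variables after $x_m$. Its integral form $J_\Lambda$ is $P_\Lambda$ times a product of factors $1-q^it^j$ with $i\ge0$, $j\geq1$ [La]. In particular $J_{(a;\emptyset)}=\mathcal E_a$. Lapointe's coefficients are
$$K_{\Omega\Lambda}=t^{-\operatorname{Inv}b}(J_\Lambda,s^*_\Omega).$$

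**Theorem B (Lapointe's conjecture).** *For all $m,\Omega,\Lambda$ we have $K_{\Omega\Lambda}\in\mathbb N[q,t]$.*

For $m=0$ this is Macdonald positivity. Our proof of Theorem B uses neither Hilbert schemes nor perverse sheaves.

Finally, fix a metaplectic degree $n$. Use the notation of [Sa], with $v=k^{-1}$. For $\mu=w\mu_0$, with $\mu_0\in A^{(n)}$ and $w$ shortest, put
$$\widetilde E_\mu=\tau_w^\vee x^{\mu_0},\qquad M^\mu=T_w^\vee x^{\mu_0}.$$
By [Sa], $\widetilde E_\mu$ is the SSV polynomial $E^{(n)}_\mu$ times a monomial in the parameters, and $M^\mu$ is its Whittaker limit $q\to\infty$. The $M^\mu$ form the standard basis of a sum of parabolic modules (§8). Declare them orthonormal, and let $\underline M^\mu$ be the Kazhdan–Lusztig basis. Let $\eta[N]$ be the weight which, read from right to left, is $(\eta,0^N,1^N,\dots,(n-1)^N)$.

**Theorem C.** *Let $\eta\in\mathbb N^m$ and $d=|\eta|$. There are Laurent monomials $\zeta_1,\dots,\zeta_d$ in $q,k,G_a$, independent of $N$ and specified in §8, such that for every $\lambda\in\mathbb N^m$*
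$$\lim_{N\to\infty}\Big\langle\underline M^{\lambda[N]},\ \prod_{i}(1-\zeta_i)\,\widetilde E_{\eta[N]}\Big\rangle=\sum_{R\subseteq[d]}K_R(v)\prod_{i\in R}\zeta_i,\qquad K_R\in\mathbb N[v^{\pm1}].$$

### 1.4 Method and sources

We write $\mathcal E_\eta$ as a weighted count of flags over a finite field. Theorems A and C then follow from purity of a direct image on $\mathbb A^d$. For Theorem B, each marked term becomes the Euler characteristic of a complex of free modules, which a depth argument shows to be a resolution.

The lattice model goes back to Lusztig [Lu]; see also Mellit [Me]. Our flag formula is a finite-field counterpart of the formula of [HHL], and the inclusion–exclusion over corners follows Carlsson–Mellit [CM]. For $m=0$, the modules of §6 are those of Tymoczko [Ty] and Guay-Paquet [GP]. The straight-line argument there is modelled on Webster [We].

## 2. Polynomials as functions on matrices

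Fix a field $\mathbb F$ with $Q$ elements and put $t=1/Q$. Identities of rational functions may be checked at infinitely many $Q$. Let $G=GL_d(\mathbb F)$, let $B$ be its upper triangular subgroup, and put $(t)_d=\prod_{i=1}^d(1-t^i)$. We write $\mathbb E$ for an average.

Let $Y_{d,m}$ be the set of $d\times(d+m)$ matrices $Z=[z\,|\,y_1\cdots y_m]$ with $z$ nilpotent. It has $Q^{d^2-d+dm}$ elements. We regard $Z$ as a module $V=\mathbb F^d$ over $\mathcal O=\mathbb F[[z]]$, together with $m$ vectors.

A lattice $L\subseteq\mathcal O^N$ of colength $d$ is the same as a $G$-orbit of tuples $(V;y_1,\dots,y_N)$ in which the $y_j$ generate $V$. The Iwahori orbit $O_a$ of $\bigoplus_i z^{a_i}\mathcal O$ is an affine space of dimension $(N-1)d-2\mathrm n(a)-\operatorname{Inv}a$. A function of $L$ is Iwahori invariant exactly when it is unchanged by the *moves*
$$y_j\mapsto cy_j+y,\qquad c\in\mathbb F^\times,\quad y\in zV+\langle y_1,\dots,y_{j-1}\rangle .$$

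Let $f\mapsto\hat f$ be the linear map sending $t^{\mathrm n(a)}H_a$ to the indicator of $O_a$. At $q=0$, (1) and (2) describe the usual Iwahori–Hecke action on these indicators. Hence
$$\widehat{\tau_if}(V;\dots,y_i,y_{i+1},\dots)=\sum_{c\in\mathbb F}\hat f(V;\dots,y_{i+1}+cy_i,y_i,\dots),\tag{4}$$
$$\widehat{\Phi f}(V;y)=\mathbf 1_{V'\ne V}\;\hat f(V';zy_N,y_1,\dots,y_{N-1}),\tag{5}$$
where $V'$ is generated by the listed vectors. Extending functions by zero to nongenerating tuples, we have in degree $d$
$$\langle f,g\rangle_N=Q^{-(N-1)d}\sum_L\hat f(L)\hat g(L)=\frac1{(t)_d}\,\mathbb E_{Y_{d,N}}[\hat f\hat g].\tag{6}$$

By (4), symmetry of $f$ in $x_{m+1},\dots,x_N$ means invariance of $\hat f$ under $GL_{N-m}(\mathbb F)$ acting on the last vectors. Any two completions of $(y_1,\dots,y_m)$ to a generating tuple are related by this group and by moves. So $\hat f$ then depends only on $(V;y_1,\dots,y_m)$.

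Setting $x_N=0$ corresponds to setting $y_N=0$. Taking $N$ large therefore identifies the degree $d$ part of $\mathcal R_m$ with the functions on $Y_{d,m}$ that are invariant under $G$ and moves. For polynomials in $x_1,\dots,x_m$ this identification is extension by zero.

**Lemma 1.** *For symmetric $s$,*
$$\widehat{sf}(V;y)=\sum_{W}\hat s(W)\,\hat f(V/W;y),$$
*summed over submodules $W$. Moreover $\hat e_k=t^{-\binom k2}\mathbf 1_{z=0}$ and $\hat h_k=1$.*

*Proof.* In $N$ variables, the right side is a sum over lattices $L'\supseteq L$ with weights depending only on $L'/L$. This operator commutes with (4) and (5). Since $T_ix_iT_i=tx_{i+1}$, it commutes with every $x_i$. It sends $1$ to $s$, so it is multiplication by $s$.

The formula for $\hat e_k$ holds because $H_a=x^a$ for $a\in\{0,1\}^N$. The formula for $\hat h_k$ follows from $\sum_i(-1)^ie_ih_{k-i}=0$ and from $\sum_i(-1)^iQ^{\binom i2}\binom ri_Q=0$, with $r=\dim\ker z>0$. ∎

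Let $\operatorname{res}:\mathcal R_m\to\mathcal R_{m-1}$ set $x_m=0$ and renumber the later variables. By Lemma 1, it corresponds to setting $y_m=0$. The definitions give
$$(f,g)=(\operatorname{res}f,g)\qquad(f\in\mathcal R_m,\ g\in\mathcal R_{m-1}).\tag{7}$$

## 3. A flag formula

Let $\psi:[d]\to[d+m+1]$ be weakly increasing with $\psi(i)>i$. Put
$$\mathfrak a_\psi=\{Z:Z_{ij}=0\text{ for }j<\psi(i)\},\qquad f_\psi(Z)=\#\{gB\in G/B:\ g^{-1}Z\in\mathfrak a_\psi\}.$$
The space $\mathfrak a_\psi$ is stable under $B$ and moves, so $f_\psi$ defines an element of $\mathcal R_m$.

Let $\eta\in\mathbb N^m$ have size $d$. Put $\eta^{(d)}=\eta$, $\eta^{(i-1)}=(\eta^{(i)})^*$, and
$$\pi(i)=i+l(\eta^{(i)}),\qquad u_i=u_{\eta^{(i)}},\qquad u_R=\prod_{i\in R}u_i .$$
The function $\pi$ is strictly increasing. Hence the *corner map*
$$p:\mathfrak a_\pi\to\mathbb A^d,\qquad p(Z)=(Z_{i,\pi(i)})_i,$$
is invariant under the unipotent radical of $B$. For $R\subseteq[d]$ put
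$$\chi_R(c)=\prod_{i\notin R}\mathbf 1_{c_i\ne0}\prod_{i\in R}(\mathbf 1_{c_i=0}-t),\qquad f_{\pi,R}(Z)=\sum_{gB:\ g^{-1}Z\in\mathfrak a_\pi}\chi_R\big(p(g^{-1}Z)\big).$$
Expanding the product gives
$$f_{\pi,R}=\sum_{A\subseteq[d]}(-1)^{|A\setminus R|}(-t)^{|R\setminus A|}f_{\pi+\mathbf 1_A}.\tag{8}$$

**Proposition 2.** *We have $t^{\mathrm n(\eta)}\hat{\mathcal E}_\eta=\sum_Ru_Rf_{\pi,R}$, and the summands are Knop's marked terms.*

*Proof.* Let $l=l(\eta)$ and $f=t^{\mathrm n(\eta^*)}\mathcal E_{\eta^*}\in\mathcal R_l$. Put $g_j=\tau_j\cdots\tau_{N-1}\Phi f$ for $l\le j\le N$.

We reach $\eta$ from $\phi\eta^*$ by moving the last entry left past zeros. In (2), the step $s_i$ has $\zeta=t^{i-l+1}u_\eta$. Let $\beta_i=(Q-1)\zeta/(1-\zeta)$ be its scalar term. Then $\beta_{i+1}(Q+\beta_i)=\beta_i$, and $\tau_ig_j=Qg_j$ for $l\le i<j-1$. Descending induction gives
$$(\tau_i+\beta_i)\cdots(\tau_{N-1}+\beta_{N-1})g_N=g_i+\beta_i\sum_{j>i}g_j .$$
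Taking $i=l$ and multiplying by $1-tu_\eta$, we get
$$t^{\mathrm n(\eta)}\mathcal E_\eta=g_l+u_\eta\Big(-tg_l+(1-t)\sum_{j>l}g_j\Big).\tag{9}$$
This is Knop's recursion [Kn1, Kn2], since the bracket equals $-t^{l+1-N}T_l\cdots T_{N-1}\Phi f$. A marked term is obtained by choosing one of the two summands at each of the $d$ steps.

By (4) and (5), for any $f\in\mathcal R_l$,
$$\hat g_j(V;y)=\sum_{V'}\hat f(V';zy_j,y_1,\dots,y_{l-1}).$$
Here $V'\supseteq zV$ runs over the hyperplanes containing $y_1,\dots,y_{j-1}$ but not $y_j$. Indeed, such a hyperplane determines the scalars in (4) by the conditions $y_i+cy_j\in V'$ for $i>j$. By invariance under moves, we may replace $y_j$ in the summand by any $\epsilon\notin V'$.

Thus $g_l$ and the bracket in (9) are sums over hyperplanes $V'\supseteq zV+\langle y_1,\dots,y_{l-1}\rangle$, with respective weights $\mathbf 1_{y_l\notin V'}$ and $\mathbf 1_{y_l\in V'}-t$.

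Take a basis of $V'$ followed by $\epsilon$. The condition on $V'$ says that the last row of $Z$ vanishes before column $\pi(d)=d+l$. The weight depends only on $Z_{d,\pi(d)}$. The argument of $\hat f$ is the submatrix on the first $d-1$ rows and $d+l-1$ columns. Induction completes the proof. ∎

## 4. Proof of Theorem A

We may assume that $\lambda,\eta\in\mathbb N^m$ both have size $d$. Let $Q$ range over the powers of one prime. Let $Y_\lambda\subseteq Y_{d,m}$ be the variety of generating tuples corresponding to $O_\lambda$. Let $IC$ be the intersection complex of its closure, normalized to be $\overline{\mathbb Q}_\ell$ on $Y_\lambda$, and let $\iota$ be its Frobenius trace function.

The variety of generating $N$-tuples maps smoothly both to $Y_{d,m}$ and to the variety of lattices. The preimages of $Y_\lambda$ and $O_\lambda$ coincide. So the Kazhdan–Lusztig theorem [KL] gives
$$\widehat{\underline M^\lambda}=v^{-2\mathrm n(\lambda)-\operatorname{Inv}\lambda}\,\iota .$$

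For $I\subseteq[d]$ let $\mathbb A^I\subseteq\mathbb A^d$ be the corresponding coordinate subspace.

**Lemma 3.** *There are polynomials $m_I\in\mathbb N[Q]$ such that*
$$\sum_{Z\in p^{-1}(c)}\iota(Z)=\sum_{I\subseteq[d]}m_I(Q)\,\mathbf 1_{c\in\mathbb A^I}.$$

*Proof.* Let $\mathfrak a=\mathfrak a_\pi$, and let $\mathfrak a'$ be the corresponding space for $\lambda$. Consider the proper map $\varpi:G\times_B\mathfrak a'\to Y_{d,m}$. By Proposition 2 at $q=0$, the open set with nonzero corners maps bijectively onto $Y_\lambda$. So $\varpi$ has smooth source and is generically bijective onto $\overline Y_\lambda$.

By the decomposition theorem [BBD], $IC$ is geometrically a direct summand of $\varpi_*\overline{\mathbb Q}_\ell$. It is the part with full support in the perverse cohomology. That part and the perverse filtration are Frobenius stable. Hence $p_!(IC|_{\mathfrak a})$ is geometrically a summand of
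$$\mathcal G=p_!\big((\varpi_*\overline{\mathbb Q}_\ell)|_{\mathfrak a}\big),$$
and its stalks are Frobenius subquotients of those of $\mathcal G$.

Stratify $\varpi^{-1}(\mathfrak a)$ by the Bruhat cells of $G/B$. Translation by unipotent elements identifies the stratum of $w$ with $\mathbb A^{\ell(w)}\times(\mathfrak a\cap w\mathfrak a')$. By unipotent invariance, $p$ depends only on the second factor. That factor is a coordinate subspace, so $p$ projects the stratum linearly onto some $\mathbb A^I$.

It follows that $\mathcal G$ is an iterated extension of complexes $\overline{\mathbb Q}_{\ell,\mathbb A^I}[-2e](-e)$. These are pure of weight zero, so $\mathcal G$ is pure. Its stalks vanish in odd degrees, and every Frobenius eigenvalue in degree $2e$ is $Q^e$.

A pure complex is geometrically a direct sum of shifted simple perverse sheaves [BBD, 5.3.8, 5.4.5]. Here these must be evenly shifted constant sheaves on the $\mathbb A^I$. The same is then true of the summand $p_!(IC|_{\mathfrak a})$. Taking traces proves the lemma. ∎

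For $Z\in Y_{d,m}$ let $e(Z)=\dim V/(zV+\langle y_1,\dots,y_m\rangle)$. Count the completions of $Z$ to a generating $N$-tuple and apply (6). Up to a power of $v$ independent of $N$ and $Q$, the pairing $\langle\underline M^\lambda,f_{\pi,R}\rangle_N$ equals
$$\frac1{|G|}\sum_{Z\in Y_{d,m}}\iota(Z)f_{\pi,R}(Z)\prod_{j=0}^{e(Z)-1}(1-t^{N-m-j}).\tag{10}$$
This has the form $\sum_{i=0}^dC_it^{iN}$, with $C_i$ independent of $N$. For each $N$ it is the value of a fixed Laurent polynomial in $v$. Using $d+1$ values of $N$ shows that each $C_i$ is given by a fixed rational function of $v$. So the $v$-adic limit is $C_0$.

The sum of $\chi_R$ over $\mathbb A^I(\mathbb F)$ vanishes unless $I=[d]\setminus R$. In that case it equals $(Q-1)^dt^{|R|}$. By Lemma 3,
$$C_0=\frac1{|B|}\sum_{Z\in\mathfrak a_\pi}\iota(Z)\chi_R(p(Z))=t^{|R|+\binom d2}\,m_{[d]\setminus R}(t^{-1}).$$
Thus each marked term contributes an element of $\mathbb N[q,v^{\pm1}]$. These contributions cannot cancel. It remains to show that their sum has no negative power of $v$. Since $\underline M^\lambda\in\sum_a\mathbb Z[v]M^a$, this follows from the next lemma.

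Let $\delta(r,r')$ be the number of pairs of positions ordered differently by the permutations $r$ and $r'$.

**Lemma 4.** *The coefficient of $M^a$ in $v^{-\operatorname{Inv}\eta}E_\eta$ has order at least $\delta(r_\eta,r_a)$ at $v=0$.*

*Proof.* We induct along (1) and (2). The operator $v^{1-N}\Phi$ applies $\phi$ to both indices. This rotates both rank sequences and preserves $\delta$.

Suppose that $\eta_i<\eta_{i+1}$, and put $b=r_\eta(i)-r_\eta(i+1)>0$. The normalized operator in (2) is $v\tau_i+O(v^{2b-1})$, and $r_{s_i\eta}=r_\eta s_i$. It produces three kinds of terms from $M^a$.

* The scalar term is harmless by the triangle inequality, since $\delta(r_\eta s_i,r_\eta)=2b-1$.
* If $a_i\ne a_{i+1}$, then $v\tau_iM^a$ contains $M^{s_ia}$ with coefficient $1$, and $\delta$ is unchanged.
* If $a_i\ge a_{i+1}$, then $v\tau_iM^a$ contains $M^a$ with coefficient $O(v^{-1})$. Here $r_\eta$ and $r_a$ order $i,i+1$ differently, so $\delta(r_\eta s_i,r_a)\le\delta(r_\eta,r_a)-1$. ∎

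This proves Theorem A.

## 5. Lapointe's pairing as an average

Fix $\sigma\in S_m$ and put $(f,g)_\sigma=t^{-\ell(\sigma)}(f,T_\sigma g)$. A *pair* will mean $(i,j)$ with $i\le d$ and $i<j\le d+m$. For $\kappa\in\{0,\dots,m\}^d$ and $w\in S_d$, define sets of pairs
$$\Gamma_\psi=\{(i,j):j<\psi(i)\},$$
$$U_w=\{(i,j):j\le d,\ w(i)<w(j)\}\cup\{(i,d+\sigma(j)):j\le\kappa_{w(i)}\}.$$

**Proposition 5.** *Let $\alpha$ be a composition of $d$ and let $m\ge j_1\ge j_2\ge\dots\ge0$. Put $\kappa=(j_1^{\alpha_1},j_2^{\alpha_2},\dots)$ and $g=\prod_ie_{\alpha_i}[X_{j_i}]$. Then*
$$(f_\psi,g)_\sigma=(1-t)^{-d}\sum_wt^{|\Gamma_\psi\cap U_w|},$$
*where $w$ runs over the longest elements of the cosets $S_\alpha w$.*

*Proof.* **Step 1: the adjoint of $e_k[X_m]$.** Let $A_kf(V;y)$ be the average of $\hat f$ over the modules $\widetilde V=\mathbb F^k\oplus V$ with
$$\tilde z=\begin{pmatrix}0&*\\0&z\end{pmatrix},\qquad \tilde y_j=\begin{pmatrix}*\\y_j\end{pmatrix}.$$
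This function is invariant under $G$ and moves. Put $\gamma_k=t^{\binom k2}/(t)_k=e_k[1/(1-t)]$. We claim that $\gamma_kA_k$ is the adjoint $D_k$ of multiplication by $e_k[X_m]$.

By the definition of the pairing, the $D_k$ have two properties, which determine them:

(a) On polynomials in $x_1,\dots,x_m$, $D_k$ is the $\langle\,,\rangle_m$-adjoint of $e_k(x_1,\dots,x_m)$.

(b) $D_k(h_jf)=\sum_i\gamma_ih_{j-i}D_{k-i}f$.

To check (a) for $\gamma_kA_k$, take polynomials $f,f'$ of degrees $d+k$ and $d$. By (6) and Lemma 1,
$$\langle f,e_kf'\rangle_m=\frac{t^{-\binom k2}}{(t)_{d+k}}\binom{d+k}k_Q\frac{Q^{k(d+m)}|Y_{d,m}|}{|Y_{d+k,m}|}\,\mathbb E[A_kf\cdot\hat f']=\gamma_k\langle A_kf,f'\rangle_m .$$

For (b), expand $\widehat{h_jf}(\widetilde V)$ as a sum over submodules $\widetilde W$. Fix the intersection $\widetilde W\cap\mathbb F^k$, of dimension $i$, and the image $W\subseteq V$. There are $Q^{(j-i)(k-i)}$ linear subspaces with these data. Each is $\tilde z$-stable with probability $Q^{-(j-i)(k-i)}$. Given that it is stable, the quotient is a uniformly random extension of $V/W$ by $\mathbb F^{k-i}$. Therefore
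$$A_k(h_jf)=\sum_i\binom ki_Qh_{j-i}A_{k-i}f .$$
Since $\gamma_k\binom ki_Q=\gamma_i\gamma_{k-i}$, the claim follows.

**Step 2: the pairing.** Let $\mathfrak u^\sigma\subseteq Y_{d,m}$ be the space where $z$ is strictly block upper triangular of type $\alpha$, and $y_{\sigma(j)}$ is supported in the rows $i$ with $\kappa_i\ge j$. We claim that
$$(f,g)_\sigma=\Big(\prod_i\gamma_{\alpha_i}\Big)\,\mathbb E_{\mathfrak u^\sigma}\hat f .\tag{11}$$
For $\sigma=1$, apply (7) and Step 1 alternately.

If $s_i\sigma>\sigma$, then in $\mathfrak u^{s_i\sigma}$ the range of $y_i$ is contained in the range of $y_{i+1}$. So (4) gives $\mathbb E_{\mathfrak u^{s_i\sigma}}\widehat{\tau_if}=Q\,\mathbb E_{\mathfrak u^\sigma}\hat f$. Since $T_i$ is self-adjoint, (11) follows by induction on $\ell(\sigma)$.

**Step 3: counting flags.** The space $\mathfrak u^\sigma$ is stable under the parabolic subgroup of type $\alpha$. Its orbit on $G/B$ indexed by $S_\alpha w$ has $Q^{\ell}\prod_i[\alpha_i]_Q!$ points, where $\ell$ is the minimal length in the coset.

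For $w$ longest in the coset, $\mathfrak a_\psi$ imposes $\ell+|\Gamma_\psi\cap U_w|$ independent conditions on $w^{-1}\mathfrak u^\sigma$. The first $\ell$ come from entries below the diagonal. Substituting in (11), and using $\gamma_k[k]_Q!=(1-t)^{-k}$, gives the result. ∎

*Example.* For $\eta=(1,0,2)$ we have $\pi=(3,4,6)$ and $(u_1,u_2,u_3)=(qt,q,q^2t^2)$. Take $g=s^*_{(1,0;2)}=e_2[X_1]e_1[X_0]-e_3[X_1]$. Propositions 2 and 5 give $(\mathcal E_\eta,g)=q^2t^2(1+q^2t^2)$. With (15) below, this gives $K_{(1,0;2),(1,0;2)}=1+q^2t^2$, in agreement with the example in [LP].

## 6. Free modules

Let $S=\mathbb C[\xi_1,\dots,\xi_{d+m}]$, with Hilbert series taken in the variable $t$. For a set of pairs $\Gamma$, let $\mathcal F_\Gamma(\kappa)$ be the $S$-module of functions $F:S_d\to S$ such that, for all $w$ and all $(i,j)\in\Gamma$:

* if $j\le d$, then $\xi_i-\xi_j$ divides $F(w)-F(w\,(i\,j))$;
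* if $j>d$ and $(i,j)\in U_w$, then $\xi_i-\xi_j$ divides $F(w)$.

Write $\mathcal F_\psi$ when $\Gamma=\Gamma_\psi$.

**Lemma 6.** *For $\kappa,\alpha$ as in Proposition 5, the module $\mathcal F_\psi(\kappa)$ is free. Its submodule of functions constant on the cosets $S_\alpha w$ has Hilbert series*
$$(1-t)^{-d-m}\sum_wt^{|\Gamma_\psi\cap U_w|},$$
*summed over longest coset representatives.*

*Proof.* Put $\Delta_w=\prod_{(i,j)\in\Gamma\cap U_w}(\xi_i-\xi_j)$. We first construct $F_w\in\mathcal F_\Gamma(\kappa)$, supported on the Bruhat interval below $w$, with $F_w(w)=\Delta_w$.

We do this for every $\Gamma$ of the form $\{(i,j):\theta_j-\theta_i<1\}$, where $\theta\in\mathbb R^{d+m}$ is generic and $\theta_1<\dots<\theta_d$. This includes $\Gamma_\psi$, by the usual realization of a Dyck path as a unit interval graph. We induct first on $\ell(w)$, and then on the number of pairs lying in both or neither of $\Gamma$ and $U_w$.

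Put $\theta'_i=4w(i)$ for $i\le d$, and $\theta'_{d+\sigma(j)}=4\#\{i:\kappa_i\ge j\}+2$. Then $\theta'_j-\theta'_i\ge2$ for pairs in $U_w$, and $\theta'_j-\theta'_i\le-2$ for all other pairs. Move in a straight line from $\theta$ to $\theta'$. Stop at the first wall of the form $\theta_j-\theta_i=1$ for a pair $(i,j)$, or $\theta_i=\theta_{i+1}$ with $i<d$. There are four cases.

1. *No wall is met.* Then $w=1$ and $\Gamma\cap U_w=\emptyset$. Take the indicator function of $1$.
2. *A pair outside $U_w$ enters $\Gamma$.* Use the function $F_w$ for the larger set.
3. *A pair $(i,j)\in U_w$ leaves $\Gamma$.* Multiply the function for the smaller set by $\xi_i-\xi_j$.
4. *The coordinates $\theta_i,\theta_{i+1}$ meet.* Then $ws_i<w$, the pair $(i,i+1)$ lies in $\Gamma$, and $s_i$ is an automorphism of the graph $\Gamma$.

In case 4, the involution $F^\dagger(u)=s_i\big(F(us_i)\big)$ preserves $\mathcal F_\Gamma(\kappa)$. Put
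$$F_w=\frac{F_{ws_i}-F_{ws_i}^\dagger}{\xi_i-\xi_{i+1}} .$$
Its values are polynomials, by the congruence for $(i,i+1)$. It satisfies that congruence because $F_w^\dagger=F_w$. It satisfies the other conditions because their linear forms are coprime to $\xi_i-\xi_{i+1}$. Its support and its value at $w$ are as required.

Now let $F\ne0$ be alternating under left multiplication by $S_\alpha$. Among the shortest coset representatives in its support, take $w$ of maximal length. If $(i,j)\in\Gamma\cap U_w$ and $j\le d$, then $w\,(i\,j)>w$, so $F(w\,(i\,j))$ is $0$ or $-F(w)$. Hence $\Delta_w$ divides $F(w)$.

By triangularity, the antisymmetrizations of the $F_w$, for shortest representatives $w$, form a basis of the alternating functions. Taking $S_\alpha$ trivial proves freeness.

Finally, let $I$ be the set of simple reflections of $S_\alpha$. The character identity
$$1=\sum_{J\subseteq I}(-1)^{|J|}\operatorname{Ind}_{\langle J\rangle}^{S_\alpha}\operatorname{sgn}$$
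converts the count of alternating functions into the stated count of invariant ones. ∎

Let $\mathcal C$ be the category with objects $\kappa\in\{0,\dots,m\}^d$, in which a morphism $\kappa\to\kappa'$ is a permutation $\rho$ with $\kappa_i\le\kappa'_{\rho(i)}$ for all $i$. Let $\mathcal A$ be the category of contravariant functors from $\mathcal C$ to finite-dimensional complex vector spaces.

Given vector spaces $W_0,\dots,W_m$, there is an exact *evaluation*
$$A\mapsto\Big(\bigoplus_\kappa A(\kappa)\otimes W_{\kappa_1}\otimes\dots\otimes W_{\kappa_d}\Big)_{S_d}.$$
It is faithful when all $\dim W_j\ge d$. The *thin* evaluation is the one with $\dim W_0=d$ and $\dim W_j=1$ for $j\ge1$.

Put $\mathsf V_j=W_0\oplus\dots\oplus W_j$ and $\mathsf V_{-1}=0$. The functor represented by $\kappa$ evaluates to $\mathsf V_{\kappa_1}\otimes\dots\otimes\mathsf V_{\kappa_d}$, and we name objects of $\mathcal A$ by their evaluations. Maps built from inclusions and permutations of tensor factors are morphisms in $\mathcal A$.

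Every endomorphism in $\mathcal C$ is invertible. So the indecomposable projectives of $\mathcal A$ are the products of Schur functors $\bigotimes_j\mathbb S_{\lambda^j}\mathsf V_j$, and the simple objects are the $\bigotimes_j\mathbb S_{\lambda^j}(\mathsf V_j/\mathsf V_{j-1})$. Define $\operatorname{ch}$ additively on projectives by
$$\operatorname{ch}\bigotimes_j\mathbb S_{\lambda^j}\mathsf V_j=\prod_js_{\lambda^j}[X_j].$$

Make $\mathcal F_\psi$ a graded contravariant functor on $\mathcal C$ by $(\rho^*F)(w)=\operatorname{sgn}(\rho)F(\rho w)$. For projective $P$ put $\mathcal F_\psi(P)=\operatorname{Hom}_{\mathcal A}(P,\mathcal F_\psi)$. This is a graded summand of a free $S$-module, hence free. At each $t=1/Q$ we have
$$(1-t)^m\operatorname{Hilb}\mathcal F_\psi(P)=(f_\psi,\operatorname{ch}P)_\sigma .\tag{12}$$
For products of exterior powers this is Proposition 5 with Lemma 6, in view of the sign twist. Those products span the Grothendieck group of projectives.

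**Lemma 7.** *If a bounded complex $P_\bullet$ of projectives has exact thin evaluation, then $\mathcal F_\psi(P_\bullet)$ is exact.*

*Proof.* Let $j\ge1$, and let $P$ be a tensor product of $d-2$ factors $\mathsf V_i$. Then $\Lambda^2(\mathsf V_j/\mathsf V_{j-1})\otimes P$ has the projective resolution
$$0\to\operatorname{Sym}^2\mathsf V_{j-1}\otimes P\to\mathsf V_{j-1}\otimes\mathsf V_j\otimes P\to\Lambda^2\mathsf V_j\otimes P .$$
Applying $\mathcal F=\mathcal F_\psi$ gives
$$0\to\mathcal F(j,j,\dots)^{s_1^*=-1}\to\mathcal F(j-1,j,\dots)\xrightarrow{1+s_1^*}\mathcal F(j-1,j-1,\dots)^{s_1^*=1}\to0 .$$
The definition of $\mathcal F$ shows that
$$\mathcal F(j-1,j,\dots)\cap\mathcal F(j,j-1,\dots)=\mathcal F(j,j,\dots).$$
This gives exactness on the left and in the middle. By (12), the Euler characteristic is zero, because
$$e_2[X_j]-e_1[X_{j-1}]e_1[X_j]+h_2[X_{j-1}]=e_2[x_j]=0 .$$
So the sequence is exact, and $\operatorname{Ext}^*\big(\Lambda^2(\mathsf V_j/\mathsf V_{j-1})\otimes P,\mathcal F\big)=0$.

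A simple object $L$ is killed by thin evaluation only if some $\lambda^j$ with $j\ge1$ has at least two rows. Then $L$ is a summand of an object
$$\Lambda^2(\mathsf V_j/\mathsf V_{j-1})\otimes\bigotimes_{i\ge3}\mathsf V_{\kappa_i}/\mathsf V_{\kappa_i-1}.$$
Resolving each of the later factors by $\mathsf V_{\kappa_i-1}\to\mathsf V_{\kappa_i}$ shows that $\operatorname{Ext}^*(L,\mathcal F)=0$.

Every composition factor of the homology of $P_\bullet$ is such an $L$. The hyper-Ext spectral sequence finishes the proof. ∎

## 7. Proof of Theorem B

Let $\Omega=(b;\mu)$ have size $d$, with $b$ decreasing. Use the notation (3).

**Lemma 8.** *There is a bounded complex of projectives*
$$\cdots\to\mathsf R_1\to\mathsf R_0\to\mathsf C^0\to\mathsf C^1\to\cdots$$
*with exact thin evaluation and with $\sum_i(-1)^i\operatorname{ch}\mathsf R_i=s^*_\Omega$.*

*Proof.* Let $\ell$ be the number of entries of $\nu$, including zeros, and put $c_i=\#\{j:b_j\ge i\}$. Consider
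$$\bigotimes_{i=1}^{\ell}\operatorname{Sym}\mathsf V_{k_i}=\operatorname{Sym}(W_0\otimes\mathbb C^\ell)\otimes\bigotimes_{j=1}^m\operatorname{Sym}(W_j\otimes\mathbb C^{[o_j,\ell]}),$$
$$\bigotimes_{i=1}^{\nu_1}\Lambda\mathsf V_{c_i}=\Lambda(W_0\otimes\mathbb C^{\nu_1})\otimes\bigotimes_{j=1}^m\Lambda(W_j\otimes\mathbb C^{[1,b_j]}).$$
The strictly lower triangular algebra $\mathfrak n^-\subset\mathfrak{gl}_\ell$ acts on the first. The strictly upper triangular algebra $\mathfrak n^+\subset\mathfrak{gl}_{\nu_1}$ acts on the second.

Let $\mathsf R_\bullet$ be the weight $\nu$ part of the Chevalley–Eilenberg homology complex of the first module. Let $\mathsf C^\bullet$ be the weight $\nu'$ part of the cohomology complex of the second. The Euler characteristic of $\mathsf R_\bullet$ is the raising-operator expansion of the determinant (3).

We compute the homology of both complexes after thin evaluation. Kostant's theorem [Ko] implies that, for a finite-dimensional semisimple module of a reductive Lie algebra, higher $\mathfrak n^-$-homology and higher $\mathfrak n^+$-cohomology vanish in dominant weights.

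Let $A$ be a module of a parabolic subalgebra containing $\mathfrak n^-$, semisimple over its Levi factor $\mathfrak l$. Let $A'$ be a semisimple $\mathfrak l$-module, with the nilradical acting trivially. Kostant's theorem for $\mathfrak l$ and the Hochschild–Serre spectral sequence give, for $\mathfrak l$-dominant $\beta$,
$$H_i(\mathfrak n^-,A\otimes A')_\beta=\bigoplus_\rho H_i(\mathfrak n^-,A)_\rho^{\oplus[L_\beta\otimes A'^*:L_\rho]},\tag{13}$$
where the $L_\rho$ are the irreducible $\mathfrak l$-modules. The same formula holds for $\mathfrak n^+$-cohomology. We use it to remove the factors $j=m,m-1,\dots,1$ in turn.

*Rows.* For the factor $j$, take the Levi whose only possibly nontrivial block is $[o_j,\ell]$. The remaining factors are modules of the parabolic, since $o_1<\dots<o_j$. By Pieri's rule, (13) removes a horizontal strip from the rows $\ge o_j$, and the weight stays dominant. The last entry may become negative, but such terms contribute zero at the end.

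Kostant's theorem for $\mathfrak{gl}_\ell$ now shows that $\mathsf R_\bullet$ has homology only in degree zero. Its dimension is the number of semistandard tableaux of shape $\nu$, in the alphabet consisting of a basis of $W_0$ followed by $1<\dots<m$, in which each $j$ occurs only in rows $\ge o_j$.

*Columns.* For the factor $j$, take the block $[1,b_j]$. Now (13) subtracts $0$ or $1$ from each of the first $b_j$ entries of the weight $\beta$, keeping those entries weakly decreasing. Initially $\beta=\nu'$, and
$$\beta_i-\beta_{i+1}\ge\#\{\text{remaining }j:\ b_j=i\}\qquad(1\le i<\nu_1).$$
These inequalities persist. The gap at $i=b_j$ drops by at most one, later gaps are unchanged, and no remaining entry of $b$ is smaller than $b_j$. So the weight stays dominant, and $\mathsf C^\bullet$ has cohomology only in degree zero. Its dimension counts the tableaux in which each $j$ occurs only in columns $\le b_j$.

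The two sets of tableaux coincide, as noted in [LP]. Since $\nu_{o_j}=b_j$, the row conditions imply the column conditions. Conversely, suppose that a letter $j$ lies above row $o_j$ in a column $\le b_j$. Then a letter $j'>j$ lies in row $o_j<o_{j'}$, which is impossible by descending induction on $j$.

*Joining the complexes.* Every box $(i,j)$ of $\nu$ satisfies $k_i\le c_j$. So symmetrizing along rows and then wedging along columns defines a morphism
$$\mathsf R_0=\bigotimes_i\operatorname{Sym}^{\nu_i}\mathsf V_{k_i}\longrightarrow\bigotimes_j\Lambda^{\nu'_j}\mathsf V_{c_j}=\mathsf C^0 .$$
Its composites with the adjacent differentials vanish. Indeed, they are restrictions of $GL(\mathsf V_m)$-maps $\operatorname{Sym}^{\nu+\beta}\to\Lambda^{\nu'}$ and $\operatorname{Sym}^\nu\to\Lambda^{\nu'+\beta}$, with $\beta$ a positive root. By Pieri's rule, source and target have no common constituent.

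The images of semistandard tableaux under this morphism are linearly independent, by the standard basis theorem [ABW]. The dimension count therefore shows that $H_0(\mathsf R)\to H^0(\mathsf C)$ is an isomorphism after thin evaluation. ∎

Apply $\mathcal F_\psi$ to this complex. By Lemma 7, the result is a bounded exact complex of graded free $S$-modules, so it splits. Hence
$$\mathcal N_\psi=\ker\big(\mathcal F_\psi(\mathsf R_0)\to\mathcal F_\psi(\mathsf R_1)\big)$$
is free, and (12) gives
$$(1-t)^m\operatorname{Hilb}\mathcal N_\psi=(f_\psi,s^*_\Omega)_\sigma .\tag{14}$$

**Proposition 9.** *For every $\eta\in\mathbb N^m$ of size $d$ and every $R\subseteq[d]$, the pairing $(f_{\pi,R},s^*_\Omega)_\sigma$ is the Hilbert series of a finite-dimensional graded vector space.*

*Proof.* Put $\ell_i=\xi_i-\xi_{\pi(i)}$ and $\mathcal N_A=\mathcal N_{\pi+\mathbf 1_A}$. Adding $i$ to $A$ adds the single pair $(i,\pi(i))$ to $\Gamma$. So, inside the module of all functions $S_d\to S$,
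$$\ell_i\mathcal N_A\subseteq\mathcal N_{A\cup i}\subseteq\mathcal N_A\qquad(i\notin A).$$
Define free modules $C_I=\big(\prod_{i\in I\cap R}\ell_i\big)\mathcal N_{I\triangle R}$. They also satisfy $\ell_iC_I\subseteq C_{I\cup i}\subseteq C_I$ for $i\notin I$.

The inclusions, with Koszul signs, make $K_j=\bigoplus_{|I|=j}C_I$ a complex of length $d$. The signed maps $\ell_i:C_I\to C_{I\cup i}$ form a null homotopy for multiplication by $\ell_i$.

Tensor this complex with $\bar S=S/(\xi_{d+1},\dots,\xi_{d+m})$. Since $\pi(i)>i$, the $\ell_i$ generate the homogeneous maximal ideal of $\bar S$. So the homology of $K\otimes\bar S$ is finite-dimensional.

The Peskine–Szpiro acyclicity lemma [PS] now applies. Over a polynomial ring in $d$ variables, a complex $0\to K_d\to\dots\to K_0$ of finite graded free modules with finite-dimensional homology has homology only in degree zero. Therefore
$$\operatorname{Hilb}H_0(K\otimes\bar S)=(1-t)^m\sum_A(-1)^{|A\setminus R|}(-t)^{|R\setminus A|}\operatorname{Hilb}\mathcal N_A .$$
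By (8) and (14), this equals $(f_{\pi,R},s^*_\Omega)_\sigma$. ∎

**Positivity.** The permutation $\sigma$ was arbitrary. So Propositions 2 and 9 show that $K_{\Omega,(\eta;\emptyset)}\in\mathbb N[q,t^{\pm1}]$ for every $\Omega$, whether or not $b$ is decreasing.

Lapointe's restriction formula [La] states that
$$\operatorname{res}J_{(a;\lambda)}=q^{a_m}t^{\#\{i\,:\,a_i<a_m\}}\,J_{(a_1,\dots,a_{m-1};\,\lambda\cup a_m)} .\tag{15}$$
For $\Lambda=(a;\lambda)$, let $\eta$ be the concatenation $(a,\lambda)$. Appending zeros to $b$ changes neither $s^*_\Omega$ nor $\operatorname{Inv}b$. By (7) and (15), $K_{\Omega\Lambda}$ is a Laurent monomial times $K_{(b,0,\dots,0;\mu),(\eta;\emptyset)}$. Hence $K_{\Omega\Lambda}\in\mathbb N[q^{\pm1},t^{\pm1}]$.

**No negative powers.** Call a rational function *regular* if it has no pole along $q=0$ or $t=0$. The coefficients of $E_\eta$ are regular. For $q$ this follows from (2). For $t$ it follows from Lemma 4, since $\delta(r_\eta,r_a)\ge\operatorname{Inv}a-\operatorname{Inv}\eta$.

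Write $P_\Lambda=\sum_\eta p_\eta E_\eta$, where $\eta$ runs over the rearrangements of $(a,\lambda,0,\dots)$ in the positions after $m$. The decreasing arrangement has coefficient $1$. Symmetry and (2) give
$$p_\eta=\frac{1-\zeta/t}{1-\zeta}\,p_{s_i\eta}\qquad(i>m,\ \eta_i<\eta_{i+1}).$$
Here $qt$ divides $\zeta$. So $J_\Lambda$ has regular coefficients in the basis $H_as_\lambda$.

It remains to check that $\langle H_a,T_\sigma H_c\rangle_m\in t^{\ell(\sigma)}\mathbb Z[t]$. We may assume that $H_a=T_wH_{a^+}$ and $H_c=T_{w'}H_{a^+}$, with $w,w'$ shortest. Let $\mathbf e$ be the sum of the $T_u$ over the stabilizer of $a^+$. Let $\operatorname{tr}$ be the standard trace of the finite Hecke algebra, so that $\operatorname{tr}(T_uT_{u'})=\delta_{uu',1}t^{\ell(u)}$. Then
$$\langle H_a,T_\sigma H_c\rangle_m=\operatorname{tr}(T_{w^{-1}}T_\sigma T_{w'}\mathbf e)=\operatorname{tr}(T_\sigma\cdot T_{w'}\mathbf eT_{w^{-1}})\in t^{\ell(\sigma)}\mathbb Z[t].$$
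Thus $K_{\Omega\Lambda}$ is regular, and Theorem B follows. ∎

## 8. Proof of Theorem C

In this section $q,k,G_a$ and the function $\sigma$ are those of [Sa]. Weights have length $r$ and are written in reverse order. Let $\bar\mu_i$ be the $Y$-eigenvalue of $\widetilde E_\mu$ attached to position $i$.

**The module.** If a simple reflection $s_i^{(n)}$ fixes $\mu_0\in A^{(n)}$, then $T_i^\vee x^{\mu_0}=kx^{\mu_0}$. This follows from the action on monomials in [Sa]; for $i=0$ one uses $\sigma(a)\sigma(n-a)=1$. The $M^\mu$ form a basis by Saied's triangularity theorem. So they are the standard basis of a sum of parabolic modules.

Write $v\tau_i$ for the Hecke generator at positions $i,i+1$. For $\mu_i<\mu_{i+1}$, the intertwiner taking $\widetilde E_\mu$ to $\widetilde E_{s_i\mu}$ is $v$ times the operator in (2), with $\zeta=\bar\mu_{i+1}/\bar\mu_i$. Adjacent equal entries satisfy $\bar\mu_i/\bar\mu_{i+1}=t$.

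The rotation $\omega\mu=(\mu_2,\dots,\mu_r,\mu_1+n)$ preserves $A^{(n)}$ and permutes the simple reflections. By the same identity for $\sigma$, it permutes the intertwiner scalars accordingly. So the operator $M^\mu\mapsto M^{\omega\mu}$ sends $\widetilde E_\mu$ to $\widetilde E_{\omega\mu}$.

**Graded lattices.** Grade $\mathbb F((z))^r$ by the exponent of $z$ modulo $n$. A graded $\mathcal O$-lattice is a periodic chain of $n$ lattices over $\mathbb F[[z^n]]$. So the graded lattices form a union of partial affine flag varieties of $GL_r(\mathbb F((z^n)))$.

The Iwahori orbits are the orbits $O_\mu$ of $L_\mu=\bigoplus_i z^{\mu_i}\mathcal O$. As usual, $M^\mu$ corresponds to $v^{\dim O_\mu}\mathbf 1_{O_\mu}$, and $\underline M^\mu$ to $v^{\dim O_\mu}$ times the trace function of the intersection complex. The scalar product is the sum over lattices.

**The flag formula.** Consider a sequence $(a_1,\dots,a_l)$ of nonnegative integers with colours $c_j\in\{0,\dots,n-1\}$. Associate to it a weight made of *zones* $0,\dots,n-1$. Zone $c$ consists of the entries $a_j+c$ with $c_j=c$, in order, followed by a long block of entries $c$. The weight $\eta[N]$ is of this form, with all colours zero.

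Replacing every entry by its zone number gives the weight of an Iwahori-fixed lattice $L^0$. A graded sublattice $L\subseteq L^0$ is the same as a graded module $V=L^0/L$ with homogeneous generators. Let $y_1,\dots,y_l$ be the generators belonging to the $a_j$.

If $a_l=0$, absorb that entry into the block. Otherwise move it past the block and regard it as the first entry of the next zone, applying $\omega^{-1}$ if $c_l=n-1$. This produces the sequence $(a_l-1,a_1,\dots,a_{l-1})$, with colours $(c_l+1,c_1,\dots,c_{l-1})$ modulo $n$.

Reversing this step is the computation of Proposition 2, carried out inside zone $c_l$. The change of zone multiplies the last generator of that zone by $z$, which is (5). The $\tau_i$ within the zone act by (4). The values of $\zeta$ along the block form a geometric progression of ratio $t$. So (9) holds up to a power of $v$, with $tu_\eta$ replaced by the ratio of the eigenvalue of the moving entry to that of the first entry of the block. Its terms are now sums over graded hyperplanes with quotient of degree $c_l$.

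Starting from $\eta[N]$, we reach $A^{(n)}$ in $d$ such steps. We define $\zeta_d,\dots,\zeta_1$ to be the successive eigenvalue ratios. Raising $N$ by one inserts an entry at the end of each zone. This multiplies every old eigenvalue by the same factor $k^{-1}\prod_{a=1}^{n-1}G_a$, so the $\zeta_i$ do not depend on $N$. Counting the simple reflections used shows that $\dim O_{\eta[N]}-Nd$ does not depend on $N$ either.

We conclude that $\prod_i(1-\zeta_i)\widetilde E_{\eta[N]}$ corresponds to the function
$$v^{\dim O_{\eta[N]}}\sum_R\Big(\prod_{i\in R}t^{-1}\zeta_i\Big)f^{\rm gr}_{\pi,R}.$$
Here $f^{\rm gr}_{\pi,R}$ is defined as in §3, using graded matrices and graded flags with the degrees prescribed above.

**Positivity.** If the graded dimensions of $V$ for $\lambda$ and $\eta$ differ, the two functions have disjoint supports and the pairing is zero.

Otherwise take $G=\prod_cGL(V_c)$, with its standard Borel subgroup $B$. The number of completions of $Z$ to a generating tuple is $Q^{Nd}$ times a polynomial in $t^N$ of degree at most $d$ with constant term $1$. The factor $Q^{Nd}$ cancels the dependence on $N$ of $v^{\dim O_{\lambda[N]}+\dim O_{\eta[N]}}$. As after (10), the limit for the term $R$ is a power of $v$ times
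$$\frac1{|B|}\sum_{Z\in\mathfrak a}\iota(Z)\chi_R(p(Z)),$$
where $\mathfrak a$ is the graded part of $\mathfrak a_\pi$.

The proof of Lemma 3 used three facts:

* the term $R=\emptyset$ for $\lambda$ is the indicator of $Y_\lambda$;
* $\mathfrak a$ and $\mathfrak a'$ are $B$-stable coordinate subspaces, and the Weyl group permutes coordinates;
* the corners are invariant under the unipotent radical of $B$.

All three hold in the graded setting. The first holds because that term is the Whittaker limit $M^{\lambda[N]}$. So Lemma 3 applies. Since $|B|$ is again $(Q-1)^d$ times a power of $Q$, the limit is a power of $v$ times $m_{[d]\setminus R}(t^{-1})$. This proves Theorem C. ∎
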